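\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathbb H}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ee}{\mathfrak e}
\newcommand{\LL}{\mathbf L}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fal}{\mathrm{Fal}}

\begin{document}

\title[Arithmetic Siegel-Weil formula at a non-special point]{Arithmetic Siegel-Weil formula and Kronecker limit formula at a non-special point}
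\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove second term identities for algebraic points of orthogonal Shimura varieties which need not have complex multiplication. We attach to such a point a Dirichlet series counting the special endomorphisms of its reductions modulo prime powers. The series has a double pole, and its second Laurent coefficient is the height of the point. This gives a Kronecker limit formula for the Faltings height of every elliptic curve without CM and every principally polarized abelian surface of Picard number one. In dimension at least three, we also prove an asymptotic arithmetic Siegel-Weil formula for the individual coefficients. The point may degenerate at the cusps.
\end{abstract}

\maketitle

\section{introduction}

The Kronecker limit formula computes the second Laurent coefficient of an Eisenstein series. At a CM point it becomes the formula of Lerch and Chowla-Selberg,
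$$
h_{\Fal}(E)=-\frac12\frac{L'(0,\chi)}{L(0,\chi)}-\frac14\log|\Delta|,
$$
for the Faltings height of an elliptic curve with CM by the maximal order of discriminant $\Delta$. Many other heights have since been recognized as second terms. Colmez's conjecture \cite{Col} and its averaged form \cite{AGHM}, \cite{YZ} concern CM abelian varieties. Kudla, Rapoport and Yang \cite{KRY} found the heights of Heegner divisors on a Shimura curve in the derivative of an Eisenstein series of weight $3/2$. Du and Yang \cite{DY} proved this arithmetic Siegel-Weil formula on $X_0(N)$, together with the modularity of the arithmetic theta function, by working out the contribution of the cusps. For higher dimensions see \cite{Ku2}, \cite{BKuhn}, and the recent papers \cite{Guo}, \cite{CZ}. In all these formulas, the cycle whose height is computed is special.

Much less is known for a point which is not special. Its intersection with the special divisors $\mathcal Z(m)$ was studied by Charles \cite{Ch} on a product of modular curves, using Autissier's height formula \cite{Au}, and by Shankar and Tang \cite{ST} on Hilbert modular surfaces. The closest work to ours is that of Shankar, Shankar, Tang and Tayou \cite{SSTT} in dimension $n\ge3$, extended to degenerating points by Tayou \cite{Ta}. They show that the finite part of the intersection has size $m^{n/2}\log m$ for most $m$, and deduce that Picard ranks jump at infinitely many primes. This leading term does not depend on the point. The height is hidden in their error terms.

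In this paper, we determine the second term. It is the height of the point, and so the Faltings height can be read off from the reductions alone, with no archimedean input.

We now fix notation and state the results. Let $(L,Q)$ be a maximal even lattice of signature $(n,2)$, $n\ge1$, with dual lattice $L^\sharp$. Put
$$
k=1+\frac n2,\qquad D=|L^\sharp/L|.
$$
Let $\mathcal M$ be the integral model over $\Z$ of the associated GSpin Shimura variety, with its special divisors $\mathcal Z(m,\mu)$ and its metrized bundle $\widehat\omega$ of weight one modular forms (see Section \ref{sect:Model}). Let $K$ be a number field of degree $d$, and let $P\in\mathcal M(K)$ be a point which lies on no special divisor. A point on a special divisor should be viewed on a smaller Shimura variety, so this only leaves out the CM points coming from signature $(0,2)$.

After enlarging $K$, the point extends to an $\OO_K$-point of a toroidal compactification. Its height is
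$$
h(P)=\frac1d\,\widehat{\deg}\,P^*\widehat\omega .
$$
We call a prime $\pp$ of $K$ bad if $P$ meets the boundary at $\pp$, and good otherwise. For a good prime, let $\Lambda_{\pp,r}$ be the positive definite lattice of special endomorphisms of $P$ over $\OO_\pp^{sh}/\pp^r$, where $\OO_\pp^{sh}$ is the strict henselization. Define
\begin{equation}\label{eq:im}
i_P(m)=\frac1d\sum_{\pp\text{ good}}\log N\pp\sum_{r\ge1}\#\{x\in\Lambda_{\pp,r}:\,Q(x)=m\}
\end{equation}
and
$$
\zeta_P(s)=\sum_{m\ge1}\frac{i_P(m)}{m^s}
=\frac1d\sum_{\pp\text{ good}}\ \sum_{r\ge1}\ \sum_{0\ne x\in\Lambda_{\pp,r}}\frac{\log N\pp}{Q(x)^s}.
$$

\begin{theorem}[Kronecker limit formula]\label{theo:limit}
The series $\zeta_P(s)$ converges for $\Re(s)>k$, and
$$
\pi^{-s}\Gamma(s)\zeta_P(s)-\frac{2^{n/2}}{\sqrt D}\left(\frac1{(s-k)^2}+\frac{2h(P)}{s-k}\right)
$$
extends holomorphically to $\Re(s)>k-\frac12$.
\end{theorem}

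The theorem applies to any K3 surface of geometric Picard number at most $19$ over a number field, through its transcendental lattice. We spell out two more classical cases.

Let $A/K$ be a semistable principally polarized abelian variety of dimension $g=1$ or $2$. The special endomorphisms are the endomorphisms of trace zero if $g=1$, and the Rosati invariant endomorphisms of trace zero if $g=2$. They satisfy $x^2=(-1)^gQ(x)$. Write $\zeta_A(s)$ for the resulting series. We normalize the Faltings height by $\|\eta\|^2=(2\pi)^{-g}|\int\eta\wedge\bar\eta|$, and $\gamma$ is Euler's constant.

\begin{corollary}\label{cor:Faltings}
Let $A$ be as above. Assume that it has no CM if $g=1$, and that its geometric Picard number is one if $g=2$. Then near $s=k=g+\frac12$ one has
$$
\pi^{-s}\Gamma(s)\zeta_A(s)=\frac g{(s-k)^2}+\frac{4h_{\Fal}(A)+g(\log4\pi+\gamma)}{s-k}+O(1).
$$
\end{corollary}

When $n\ge3$ we can treat the coefficients one at a time. For $\tau=u+iv$, let
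$$
E(\tau,s)=\sum_{\gamma'\in\Gamma'_\infty\backslash\Gamma'}(v^se_0)\mid_k\gamma'=v^se_0+\cdots
$$
be the Eisenstein series of weight $k$ for the Weil representation $\rho_L$. Let $a(m)$ and $b(m,v)$ be the coefficients of $q^me_0$ in $E(\tau,0)$ and in $E'(\tau,0)$. As in \cite{Ku2}, put $\kappa(m)=\lim_{v\to\infty}b(m,v)$.

\begin{theorem}[Arithmetic Siegel-Weil formula]\label{maintheo}
Assume $n\ge3$. Then for all $m\ge1$
$$
i_P(m)=-\frac12\kappa(m)-h(P)a(m)-S(m)+O\big(m^{\frac n2-\frac1{13}}\log2m\big),
$$
where
$$
S(m)\ge0\quad\text{and}\quad\sum_{m\le X}S(m)\ll X^{\frac n2}\log^3X\quad(X\ge2).
$$
In particular,
$$
h(P)=\limsup_{m\to\infty}\frac{i_P(m)+\frac12\kappa(m)}{|a(m)|},
$$
and the limit exists outside a set of integers with $O(\log^5X)$ elements up to $X$.
\end{theorem}

Here $-a(m)\asymp m^{n/2}$. So, up to logarithms, the sum of all the defects $S(m)$ with $m\le X$ is no larger than one coefficient.

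There are three main ingredients in the proofs. The first is the following modularity statement. We write $I(m,\mu)$ for the finite intersection number of $P$ with the closure of $\mathcal Z(m,\mu)$, divided by $d$, bad primes included. It is zero for $m\le0$. We write $\Xi_\sigma(m,\mu,v)$ for the value of Kudla's Green function \cite{Ku1} at $P^\sigma$, for $\sigma:K\to\C$.

\begin{theorem}\label{theo:modularity}
For each bad prime $\pp$ there is a boundary term $\Xi_\pp(m,\mu,v)$, of the form \eqref{eq:Xi}, such that
\begin{align*}
\phi_P(\tau)={}&\sum_{m,\mu}\Big(I(m,\mu)+\frac1{2d}\sum_\sigma\Xi_\sigma(m,\mu,v)+\sum_{\pp\text{ bad}}\Xi_\pp(m,\mu,v)\Big)q^me_\mu\\
&-\Big(h(P)+\frac12\log v\Big)e_0
\end{align*}
is a smooth modular form of weight $k$ for $\rho_L$. As $v\to\infty$,
$$
\phi_P(\tau)=-\Big(h(P)+\frac12\log v\Big)e_0+O(v^{-1/2}).
$$
\end{theorem}

For $n=1$ the boundary terms have the shape of the cusp multiplicities in \cite{DY}; see \cite{BZ} and \cite{EGT} for their geometric counterparts in higher dimension. We deduce Theorem \ref{theo:modularity} from the theorem of Howard and Madapusi Pera \cite{HM}, following the method of Ehlen and Sankaran \cite{ES}.

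The second ingredient is an asymptotic evaluation of Kudla's Green functions at one fixed point, including the constant term. The third is a bound for their logarithmic singularities, since $P^\sigma$ may be extremely close to a special divisor. For this we use an idea of \cite{SSTT}: the global height bounds the proximity to each single divisor, and this forces the close divisors to be far from each other.

The paper has two parts. Part 1 is analytic. Section \ref{sect:Theta} contains a modularity criterion, and Section \ref{sect:Green} contains the estimates for Green functions. In Part 2, we recall what we need about integral models in Section \ref{sect:Model}. We prove Theorem \ref{theo:modularity} in Section \ref{sect:Modularity}, and the other results in Section \ref{sect:Proof}.

Finally, we point out two limitations. Theorem \ref{maintheo} is not proved for $n\le2$. We also cannot remove its exceptional set. That would seem to require lower bounds for linear forms in the periods of $P$ which are better than Liouville's.

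\part{Theta functions and Kudla's Green functions}

\section{Basic set-up and theta lifting}\label{sect:Theta}

In this part $L$ is any even lattice of signature $(n,2)$, with $(x,x)=2Q(x)$. Implied constants may depend on the lattices and points that have been fixed. We put
$$
\theta=\max\Big(k-1,\frac k2\Big),\qquad\text{so that}\quad\frac n2\le\theta\le k-\frac34 .
$$

Let $\Gamma'$ be the metaplectic cover of $\SL_2(\Z)$. Its Weil representation on $\C[L^\sharp/L]$ is given by
$$
\rho_L(T)e_\mu=e(Q(\mu))e_\mu,\qquad
\rho_L(S)e_\mu=\frac{e(\frac{2-n}8)}{\sqrt D}\sum_\nu e(-(\mu,\nu))e_\nu .
$$
A modular form will mean a smooth function on $\H$ which transforms under $\rho_L$ with some weight. We write its Fourier expansion as $F=\sum F(m,\mu,v)q^me_\mu$, and drop $\mu$ from the notation when $\mu=0$. The operator $\LL=-2iv^2\partial/\partial\bar\tau$ lowers the weight by $2$, and acts on the coefficients as $v^2\partial/\partial v$.

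Let $M$ be an even lattice of signature $(n-2+r,r)$ with $r\in\{0,1,2\}$, and let $z\subset M_\R$ be a negative subspace of dimension $r$. Write $x=x_++x_z$ with $x_z\in z$ and $x_+\perp z$, and put
$$
R(x)=-(x_z,x_z),\qquad\|x\|^2=(x_+,x_+)+R(x)=2Q(x)+2R(x).
$$
We consider modular forms of weight $k-2$ of the shape
\begin{equation}\label{eq:Theta}
\Theta(\tau)=v^{r/2}\sum_{x\in M^\sharp}e^{-2\pi vR(x)}q^{Q(x)}\ee(x),\qquad \ee:M^\sharp/M\to\R[L^\sharp/L],
\end{equation}
of two kinds.
\begin{enumerate}
\item \emph{Interior theta functions.} Here $r=2$, the lattice $M$ is in the genus of $L$, and $\ee(x)=e_x$ under an identification of the discriminant forms. We require $R(x)\ne0$ for all $0\ne x\in M$.
\item \emph{Boundary theta functions.} Here $r=0$ or $1$, and $\ee$ is any map for which $\Theta$ is modular.
\end{enumerate}
With $\beta_s(y)=\int_1^\infty e^{-yt}t^{-s}dt$, define
\begin{equation}\label{eq:Xi}
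\Xi_\Theta(m,\mu,v)=v^{\frac r2-1}\sum_{Q(x)=m}\beta_{2-\frac r2}(2\pi vR(x))\,\ee(x)_\mu ,
\end{equation}
where $x=0$ is omitted if $r=2$. Apart from that omitted term, this equals $\int_v^\infty\Theta(m,\mu,t)t^{-2}dt$. For $r=2$ it is the value at $z$ of Kudla's Green function.

Let $M^!_{2-k}$ be the space of weakly holomorphic forms $f=\sum c(m,\mu)q^me_\mu$ of weight $2-k$ for $\bar\rho_L$. The regularized theta lifting of \cite{Bo1} is
$$
\Phi(f,\Theta)=\lim_{T\to\infty}\Big(\int_{\mathcal F_T}\langle f,\Theta\rangle\frac{du\,dv}{v^2}-\delta_{r,2}\,c(0,0)\log T\Big).
$$
Here $\langle f,\Theta\rangle=\sum f_\mu\Theta_\mu$, and $\mathcal F_T$ is the part $v\le T$ of the standard fundamental domain. We extend $\Xi_\Theta$ and $\Phi(f,\Theta)$ linearly in $\Theta$.

\begin{lemma}\label{lem:boundary}
Let $\Theta$ be a boundary theta function.
\begin{enumerate}
\item For $0<v\le1$, one has $\sum_{m\in\Z}|\Xi_\Theta(m,v)|e^{-2\pi mv}\ll v^{\frac12-k}$.
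\item For $m\ge1$, one has $\Xi_\Theta(m,1/m)\ll m^{n/2}$. If $n\ge3$, then $\Xi_\Theta(m,1/m)\ll m^{\frac n2-\frac14}$.
\end{enumerate}
\end{lemma}

\begin{proof}
One has $|\Xi_\Theta(m,v)|\ll v^{\frac r2-1}\sum_{Q(x)=m}e^{-2\pi vR(x)}$, and $M$ has rank $l=n-2+2r$. So the sum in (1) is
$$
\ll v^{\frac r2-1}\sum_xe^{-\pi v\|x\|^2}\ll v^{-(n+r)/2}.
$$

A line with anisotropic direction meets the quadric $Q=m$ at most twice. Hence, for $Y\ge1$, there are $O(Y^{(l-1)/2})$ vectors with $Q(x)=m$ and $\|x\|^2\le Y$. This gives $\Xi_\Theta(m,1/m)\ll m^{(n-1+r)/2}$.

It remains to treat $r=1$ and $n\ge3$. Then $M_\Q$ contains a positive definite plane. Fixing the projection of $x$ to its orthogonal complement, and using the divisor bound for a binary form, we improve the count to $O(Y^{\frac n2-1+\epsilon})$. So $\Xi_\Theta(m,1/m)\ll m^{\frac{n-1}2+\epsilon}$.
\end{proof}

\begin{lemma}\label{lem:Hecke}
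Let $\alpha=0$ or $\frac12$, and let $F$ be a modular form of weight $k$ with $F\ll v^{-\alpha}\log(2+v)$ for $v\ge\frac12$. Then for $m\ge1$
$$
F(m,1/m)\ll(m^{k/2}+m^{k-1-\alpha})\log^22m .
$$
\end{lemma}

\begin{proof}
Let $v=1/m$, and let $H(u)$ be the largest imaginary part in the $\SL_2(\Z)$-orbit of $u+iv$. Then $\frac12\le H(u)\le m$. As $\rho_L$ is unitary,
$$
|F(u+iv)|\ll m^{k/2}H(u)^{\frac k2-\alpha}\log2m .
$$
If $H(u)\ge Y>1$, there is a fraction $a/c$ with $c\le(vY)^{-1/2}$ and $|u-a/c|\le c^{-1}\sqrt{v/Y}$. These $u\in[0,1]$ form a set of measure $O(1/Y)$. So
$$
\int_0^1H(u)^{\frac k2-\alpha}du\ll(1+m^{\frac k2-\alpha-1})\log2m,
$$
and the lemma follows.
\end{proof}

The next proposition is a variant of an argument in \cite{ES}.

\begin{proposition}\label{prop:criterion}
Let $g$ be a real linear combination of interior and boundary theta functions, in which the coefficients of the interior ones add up to $\frac12$. Let $h$ and $I(m,\mu)$ be real numbers, with $I(m,\mu)=0$ for $m\le0$, such that
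\begin{equation}\label{eq:relation}
c(0,0)h=\sum_{m,\mu}c(-m,\mu)I(m,\mu)+\Phi(f,g)\quad\text{for all }f\in M^!_{2-k}.
\end{equation}
Then
$$
\phi=\sum_{m,\mu}\big(I(m,\mu)+\Xi_g(m,\mu,v)\big)q^me_\mu-\Big(h+\frac12\log v\Big)e_0
$$
is a modular form of weight $k$, and $\phi=-(h+\frac12\log v)e_0+O(v^{-1/2})$ as $v\to\infty$.
\end{proposition}

\begin{proof}
We first solve $\LL F=-g$ near the cusp. One has
$$
g=\tfrac12ve_0+v^{1/2}w_1+w_0+g_1,
$$
with $\rho_L(T)$-invariant vectors $w_0,w_1$ and an exponentially decreasing function $g_1$. Let $N$ be the level of $L$ and $t=q^{1/N}$. The equation $\LL F_1=-g_1$ prescribes $\partial F_1/\partial\bar t$ to be a function which is $O(|t|^{\epsilon-1})$ for some $\epsilon>0$. This function lies in $L^p$ for some $p>2$. So its Cauchy transform on a small disc is H\"older continuous, and it is smooth away from $0$. Subtracting the value at $0$ and averaging under $T$, we get an exponentially decreasing $T$-equivariant solution $F_1$. Thus
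$$
F_\infty=-\tfrac12(\log v)e_0+2v^{-1/2}w_1+v^{-1}w_0+F_1
$$
solves $\LL F_\infty=-g$ near the cusp.

The equation is also solvable near every other point of the modular curve. The obstruction to gluing lies in $H^1$ of a vector bundle on a compact orbifold curve, and it vanishes once we allow a pole of high order at the cusp. We obtain a modular form $F$ of weight $k$ such that $\LL F=-g$ and $F-F_\infty$ is meromorphic at the cusp. Its coefficients are
$$
F(m,\mu,v)=\beta(m,\mu)+\Xi_g(m,\mu,v)-\tfrac12\delta\log v,
$$
where $\delta=1$ if $(m,\mu)=(0,0)$ and $\delta=0$ otherwise. The constants $\beta(m,\mu)$ vanish for $m\ll0$.

By Stokes' theorem,
$$
\int_{\mathcal F_T}\langle f,g\rangle\frac{du\,dv}{v^2}=-\sum_{m,\mu}c(-m,\mu)F(m,\mu,T).
$$
Each $\Xi_g(m,\mu,T)$ tends to $0$ as $T\to\infty$. If $Q(x)=m<0$, then $R(x)\ge2|m|$. So for $m<0$ and $T\ge2$ one has $\Xi_g(m,\mu,T)\ll e^{-4\pi|m|(T-1)}$, while $c(-m,\mu)\ll e^{C\sqrt{|m|}}$. Therefore
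$$
\Phi(f,g)=-\sum_{m,\mu}c(-m,\mu)\beta(m,\mu).
$$
Now \eqref{eq:relation} says that the formal Laurent series
$$
G=\sum_{m,\mu}\big(I(m,\mu)-h\delta-\beta(m,\mu)\big)q^me_\mu
$$
pairs to zero with $M^!_{2-k}$. We apply Borcherds' criterion \cite[Theorem 3.1]{Bo2} to the product of $G$ with a large power of the discriminant function. It shows that $G$ is a weakly holomorphic modular form of weight $k$. So $\phi=F+G$ is modular.

Finally, $\phi-F_\infty$ is meromorphic at the cusp. Letting $v\to\infty$ in its coefficients of index $m\le0$, we see that it has no pole and that its constant term is $-he_0$.
\end{proof}

\section{Kudla's Green function at a fixed point}\label{sect:Green}

In this section we fix an interior theta function $\Theta$. We denote its lattice by $L$ and write $\Xi=\Xi_\Theta$. For $m\ge1$, put
$$
N(m,t)=\sum_{x\in L,\ Q(x)=m}e^{-2\pi tR(x)},\qquad\text{so that}\quad\Xi(m,v)=\int_v^\infty N(m,t)\frac{dt}t .
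$$

\subsection{Two lemmas}

The first lemma is our form of the idea from \cite{SSTT} mentioned in the introduction. It will be used at both the infinite and the bad places.

\begin{lemma}\label{lem:separation}
Let $\Lambda$ be a lattice in a Euclidean space, and let $\lambda:\Lambda-\{0\}\to[0,\infty)$ be a function with the following properties.
\begin{enumerate}
\item[(a)] $\lambda(x-x')\ge\min(\lambda(x),\lambda(x'))-2$ for $x\ne x'$.
\item[(b)] $\lambda(x)\ll\|x\|^{2\theta}\log^2(2+\|x\|)$.
\item[(c)] For $X\ge2$, there are $O(X^{n/2})$ vectors with $\|x\|^2\le X$ and $\lambda(x)>0$. For some constant $C$, those among them with $\lambda(x)\ge C\log X$ span a space of dimension at most $n$.
\end{enumerate}
Then $\sum_{0<\|x\|^2\le X}\lambda(x)\ll X^\theta\log^3X$.
\end{lemma}

\begin{proof}
Let $B\ge B_0=\max(4,C\log X)$, and suppose that the set
$$
\mathcal S_B=\{x:\,0<\|x\|^2\le X,\ \lambda(x)\ge B\}
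$$
is not empty. Let $\rho\le\sqrt X$ be the least distance between two points of $\mathcal S_B\cup\{0\}$. By (a) and (b), $B\ll\rho^{2\theta}\log^2X$. By (c), the set lies in a ball of radius $\sqrt X$ and dimension at most $n$. Since $n\le2\theta$, we get
$$
\#\mathcal S_B\le(3\sqrt X/\rho)^n\le(3\sqrt X/\rho)^{2\theta}\ll\frac{X^\theta\log^2X}B .
$$
Integrate this over $B_0\le B\ll X^\theta\log^2X$. The remaining range $B<B_0$ contributes $O(X^{n/2}\log X)$ by (c).
\end{proof}

For the second lemma, assume $n\ge3$, so that the Eisenstein series converge absolutely. Put
$$
N^E(m,t)=t\,\frac{\partial}{\partial t}b(m,t),\qquad W(y)=\int_0^\infty(1+p)^{k-2}e^{-4\pi yp}dp .
$$

\begin{lemma}\label{lem:circle}
Assume $n\ge3$. For $m\ge1$ and $t\ge1/m$, one has
$$
N^E(m,t)\ll\frac{m^{k-1}}{mt},\qquad N(m,t)-N^E(m,t)\ll m^{k/2}(mt)^{\frac k2+1}.
$$
\end{lemma}

\begin{proof}
We use the circle method. Let $\tau_1=\beta+iv_1$ and $\tau_2=\beta+iv_2$ with $v_1,v_2>0$. Writing both factors below as Laplace transforms, one finds
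\begin{equation}\label{eq:integral}
\int_\R(-i\tau_1)^{1-k}(i\bar\tau_2)^{-1}e(-m\tau_1)\,d\beta=\frac{(2\pi)^km^{k-1}}{\Gamma(k-1)}\,W\Big(\frac{m(v_1+v_2)}2\Big).
\end{equation}
Take $y=2mt-1\ge1$, $v_1=1/m$ and $v_2=y/m$, and let
$$
\mathcal G(u)=\sum_{x\in L}e(uQ(x))\,e^{-\pi v_1(x_+,x_+)-\pi v_2R(x)}.
$$
Then $N(m,t)=e^{2\pi}\int_0^1\mathcal G(u)e(-mu)\,du$.

Use the Farey dissection of order $C=\lfloor\sqrt m\rfloor$. The arc around $a/c$ consists of points $u=a/c+\beta$ with $|\beta|\le1/(cC)$, and it contains all those with $|\beta|\le1/(2cC)$. On this arc, Poisson summation gives
$$
\mathcal G(u)=\frac{(-i\tau_1)^{1-k}(i\bar\tau_2)^{-1}}{c^{2k}\sqrt D}\sum_{\xi\in L^\sharp}G(a,c,\xi)\,e\Big(-\frac{Q(\xi_+)}{c^2\tau_1}-\frac{Q(\xi_z)}{c^2\bar\tau_2}\Big),
$$
with the Gauss sums
$$
G(a,c,\xi)=\sum_{x\in L/cL}e\Big(\frac{aQ(x)+(x,\xi)}c\Big)\ll c^k .
$$
Let $Y=(mc^2|\tau_1|^2)^{-1}$. Then $Y\ge\frac15$ and $|\tau_1|\le|\tau_2|\le y|\tau_1|$. So for some $c_0>0$, the terms $\xi\ne0$ are
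$$
\ll(mY)^{k/2}\sum_{\xi\ne0}e^{-\pi Y((\xi_+,\xi_+)+R(\xi)/y)}\ll(mY)^{k/2}\,y\,e^{-c_0Y/y}\ll m^{k/2}y^{\frac k2+1}.
$$
In the term $\xi=0$ we extend the integral over $\beta$ to $\R$. The total error is $\ll\sum_{c\le C}c^{1-k}(cC)^{k-1}\ll m^{k/2}$. By \eqref{eq:integral} we obtain
\begin{equation}\label{eq:N}
N(m,t)=\alpha(m)W(mt)+O\big(m^{k/2}(mt)^{\frac k2+1}\big),
\end{equation}
where $\alpha(m)$ does not depend on $t$. Since $k>2$, one has $\alpha(m)\ll m^{k-1}\sum_cc^{1-k}\ll m^{k-1}$.

On the other hand, $tN^E(m,t)$ is the $m$-th coefficient of
$$
\LL E'(\tau,0)=\sum_{\gamma'\in\Gamma'_\infty\backslash\Gamma'}(ve_0)\mid_{k-2}\gamma'=ve_0+O(v^{2-k}).
$$
Each term other than $ve_0$ is a constant vector times a translate of $v\tau^{1-k}\bar\tau^{-1}$. So \eqref{eq:integral}, with $v_1=v_2=t$, gives $N^E(m,t)=\alpha^E(m)W(mt)$ for some constant $\alpha^E(m)$.

The function $v^{\frac k2-1}|\Theta-\LL E'(\tau,0)|$ is invariant and bounded. Hence $N(m,1/m)-N^E(m,1/m)\ll m^{k/2}$. Comparing with \eqref{eq:N} at $t=1/m$, we get $\alpha(m)-\alpha^E(m)\ll m^{k/2}$. As $W(y)\ll1/y$ for $y\ge1$, both claims follow.
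\end{proof}

\subsection{Asymptotics of the Green functions}

\begin{proposition}\label{prop:single}
Assume $n\ge3$. Then for $m\ge1$
$$
\Xi(m,1/m)+b(m,1/m)=\kappa(m)+\Xi(m,1)+O\big(m^{\frac n2-\frac1{13}}\log2m\big).
$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:circle} the limit $\kappa(m)$ exists, and
$$
\Xi(m,1/m)+b(m,1/m)-\kappa(m)=\int_{1/m}^\infty\big(N(m,t)-N^E(m,t)\big)\frac{dt}t .
$$
Let $T=m^{1/13}$. Since $k\ge\frac52$, one has $m^{k/2}T^{\frac k2+1}\le m^{k-1}/T$. So the lemma bounds each of the following by $O(m^{k-1}/T)$: the integral over $[1/m,T/m]$, the integral of $N^E$ over $[T/m,\infty)$, and the value $N(m,T/m)$. As $N(m,t)$ decreases in $t$, its integral over $[T/m,1]$ is at most $N(m,T/m)\log m$. Its integral over $[1,\infty)$ is $\Xi(m,1)$.
\end{proof}

The hypothesis of the next proposition fails for suitable Liouville type points $z$. We will see in Part 2 that algebraic points satisfy it.

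\begin{proposition}\label{prop:sum}
Let $n\ge1$, and assume that $\Xi(m,1/m)\ll m^\theta\log^22m$ for $m\ge1$.
\begin{enumerate}
\item For $X\ge2$, one has $\sum_{1\le m\le X}\Xi(m,1)\ll X^\theta\log^3X$.
\item For $0<v\le1$, one has
$$
\sum_{m\in\Z}\Xi(m,v)e^{-2\pi mv}=\frac{\log2}{\sqrt D}\,v^{-k}+O\big(v^{-\theta}\log^3(2/v)\big).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda(x)=\max(0,-\log R(x))$. Then
\begin{equation}\label{eq:beta}
\lambda(x)-O(1)\le\beta_1(2\pi R(x))\ll e^{-2\pi R(x)}(1+\lambda(x)).
\end{equation}
We check the conditions of Lemma \ref{lem:separation}. Condition (a) holds because $R(x-x')\le4\max(R(x),R(x'))$.

If $x\ne0$ and $R(x)$ is below a small constant, then $m=Q(x)=\frac12\|x\|^2-R(x)$ is positive. In this case $\beta_1(2\pi R(x))\le\Xi(m,1/m)$, and (b) follows from the hypothesis.

The vectors in (c) lie within distance $1$ of the $n$-dimensional space $z^\perp$, so there are $O(X^{n/2})$ of them. Suppose that $x_0,\dots,x_n$ are linearly independent, with $\|x_j\|^2\le X$ and $\lambda(x_j)\ge B>0$. Their projections to $z^\perp$ are dependent, so
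$$
1\ll\|x_0\wedge\dots\wedge x_n\|\ll e^{-B/2}X^{n/2}.
$$
This proves (c). We conclude that
\begin{equation}\label{eq:lambda}
\sum_{0<\|x\|^2\le X}\lambda(x)\ll X^\theta\log^3X .
\end{equation}
Since $\sum_{0<Q(x)\le X}e^{-2\pi R(x)}\ll X^{n/2}$, claim (1) follows from \eqref{eq:beta} and \eqref{eq:lambda}.

The sum in (2) equals
$$
\int_1^\infty\sum_{0\ne x\in L}e^{-\pi v((x_+,x_+)+(2t-1)R(x))}\frac{dt}t .
$$
For $t\le1/v$, Poisson summation evaluates the inner sum as
$$
\frac{v^{-k}}{(2t-1)\sqrt D}\big(1+O(vt)\big)-1 .
$$
As $\int_1^\infty\frac{dt}{t(2t-1)}=\log2$, this range gives the main term with an error $O(v^{1-k}\log(2/v))$. By \eqref{eq:beta}, the range $t\ge1/v$ gives
$$
\sum_{x\ne0}\beta_1(2\pi R(x))e^{-2\pi vQ(x)}\ll\sum_xe^{-\pi v(x_+,x_+)-\pi R(x)}+\sum_{x\ne0}\lambda(x)e^{-\pi v\|x\|^2}.
$$
The first sum is $O(v^{-n/2})$. The second is $O(v^{-\theta}\log^3(2/v))$ by \eqref{eq:lambda}.
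\end{proof}

\part{Arithmetic intersection and the second term}

From now on $L$ is maximal, and $P$ is as in the introduction.

\section{The integral model and Borcherds products}\label{sect:Model}

This section collects the results that we quote.

\subsection{Integral model}

The stack $\mathcal M$ is constructed in \cite[Section 4]{AGHM}. It is normal and flat over $\Z$. It carries effective Cartier divisors $\mathcal Z(m,\mu)$, for $m>0$ and $\mu\in L^\sharp/L$, and a line bundle $\omega$. Over $\C$, the fibers of $\omega$ are the isotropic lines $\C w\subset L_\C$ with $(w,\bar w)<0$. We use the metric of \cite{HM},
\begin{equation}\label{eq:metric}
\|w\|^2=-\frac{(w,\bar w)}{4\pi e^\gamma}.
\end{equation}

The divisor $\mathcal Z(m)=\mathcal Z(m,0)$ classifies special endomorphisms $x$ with $Q(x)=m$. So at a good prime, the local intersection number is
\begin{equation}\label{eq:local}
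(P\cdot\mathcal Z(m))_\pp=\sum_{r\ge1}\#\{x\in\Lambda_{\pp,r}:\,Q(x)=m\},
\end{equation}
with $\Lambda_{\pp,1}\supseteq\Lambda_{\pp,2}\supseteq\cdots$; see \cite[Section 7]{SSTT}.

Each complex point $P^\sigma$ determines a lattice in the genus of $L$ and a negative plane $z$. Since $P$ lies on no special divisor, these define an interior theta function $\Theta_\sigma$, and $\Xi_\sigma=\Xi_{\Theta_\sigma}$.

\begin{theorem}[{\cite[Theorem A]{HM}}]\label{theo:HM}
Let $f\in M^!_{2-k}$ have integral coefficients. After $f$ is replaced by a positive multiple, there is a rational section $\psi(f)$ of $\omega^{c(0,0)}$ on $\mathcal M$ with
$$
\Div\psi(f)=\sum_{m>0,\,\mu}c(-m,\mu)\mathcal Z(m,\mu),
$$
such that $-2\log\|\psi(f)\|$ is the regularized theta lifting of $f$. In particular, $-2\log\|\psi(f)(P^\sigma)\|=\Phi(f,\Theta_\sigma)$.
\end{theorem}

\subsection{The boundary}

By \cite[Theorem 4.1.5]{Ma}, the stack $\mathcal M$ has normal toroidal compactifications which are proper over $\Z$ and whose strata are flat over $\Z$. The bundle $\omega$ extends canonically to them. We refer to \cite[Section 2]{Ta} for a summary. We keep the notation $\mathcal Z(m,\mu)$ for the Zariski closures.

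At a bad prime, the valuations of the toroidal coordinates of $P$ define a rational ray. We choose a cone decomposition which contains these finitely many rays. Then at each bad prime, $P$ meets the boundary in a stratum of codimension one.

\begin{proposition}\label{prop:cusp}
Let $\pp$ be a bad prime, and let $\mathcal B$ be the boundary divisor which $P$ meets at $\pp$.
\begin{enumerate}
\item The divisors $\mathcal B$ and $\mathcal Z(m,\mu)$ are Cartier near the reduction of $P$. There is a decreasing sequence of positive definite lattices $\Lambda_{\pp,r}$, of rank at most $n-1$, for which \eqref{eq:local} holds.
\item There is a boundary theta function $\Theta_{\mathcal B}$, independent of $f$, such that $\ord_{\mathcal B}\psi(f)=\Phi(f,\Theta_{\mathcal B})$.
\end{enumerate}
\end{proposition}

Part (1) is the description of the special divisors in the formal completion along $\mathcal B$ given in \cite[Sections 2 and 5]{Ta}. There are two cases. If $\mathcal B$ belongs to an isotropic plane $J$, let $M=\Lambda=J^\perp/J$. If it belongs to an isotropic line $J$ and a negative ray $z$ in $M=J^\perp/J$, let $\Lambda=M\cap z^\perp$. Each $x\in\Lambda$ defines a map $u_x$ from the formal chart to an elliptic curve in the first case, and to $\mathbb G_m$ in the second. It is additive in $x$, and $\mathcal Z(m)$ is the sum of the divisors $u_x=1$ with $Q(x)=m$. So one takes
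$$
\Lambda_{\pp,r}=\{x\in\Lambda:\,u_x(P)\equiv1\bmod\pp^r\}.
$$

In part (2), the order can be computed over $\C$ because $\mathcal B$ is flat. For an isotropic line, it is given by the Weyl vector of \cite[Section 10 and Theorem 13.3]{Bo1}, which is a constant times the theta lifting for $(M,z)$. For an isotropic plane, it is a constant times the theta lifting for the definite lattice $M$, by \cite{Ku3}. Both cases are also contained in \cite[Theorem 5.2]{BZ}. The constant is absorbed in the map $\ee$ of \eqref{eq:Theta}.

\section{Modularity of the arithmetic theta function of a point}\label{sect:Modularity}

For $m>0$, the numbers in Theorem \ref{theo:modularity} are
$$
I(m,\mu)=\frac1d\sum_{\text{all }\pp}(P\cdot\mathcal Z(m,\mu))_\pp\log N\pp .
$$
For a bad prime $\pp$ with boundary divisor $\mathcal B$, put
$$
\Theta_\pp=\frac{(P\cdot\mathcal B)_\pp\log N\pp}d\,\Theta_{\mathcal B},\qquad\Xi_\pp=\Xi_{\Theta_\pp}.
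$$

{\bf Proof of Theorem \ref{theo:modularity}}:
Let $f$ be as in Theorem \ref{theo:HM}. The section $\psi(f)$ has neither a zero nor a pole at the generic point of $P$. So we can use it to compute the arithmetic degree:
$$
d\,c(0,0)h(P)=\sum_\pp\ord_\pp\big(P^*\psi(f)\big)\log N\pp-\sum_\sigma\log\|\psi(f)(P^\sigma)\| .
$$
At a good prime,
$$
\ord_\pp\big(P^*\psi(f)\big)=\sum_{m>0,\,\mu}c(-m,\mu)(P\cdot\mathcal Z(m,\mu))_\pp .
$$
At a bad prime, Proposition \ref{prop:cusp} adds the term $(P\cdot\mathcal B)_\pp\,\Phi(f,\Theta_{\mathcal B})$. This proves \eqref{eq:relation} for $f$, with $h=h(P)$ and
$$
g=\frac1{2d}\sum_\sigma\Theta_\sigma+\sum_{\pp\text{ bad}}\Theta_\pp .
$$
The space $M^!_{2-k}$ has a basis with integral coefficients \cite{McG}, so \eqref{eq:relation} holds for every $f$. Now apply Proposition \ref{prop:criterion}. \qed

\begin{corollary}\label{cor:bounds}
\begin{enumerate}
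\item Every $\Theta_\sigma$ satisfies the hypothesis of Proposition \ref{prop:sum}, and $I(m)\ll m^\theta\log^22m$.
\item Let $\pp$ be a prime for which $\Lambda_{\pp,1}$ has rank at most $n$, for instance a bad prime. Then
$$
\sum_{m\le X}(P\cdot\mathcal Z(m))_\pp\ll X^\theta\log^3X .
$$
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:Hecke} to $\phi_P$ with $\alpha=0$, and Lemma \ref{lem:boundary}(2) to the boundary terms. This gives
$$
I(m)+\frac1{2d}\sum_\sigma\Xi_\sigma(m,1/m)\ll m^\theta\log^22m .
$$
The contribution of each place to the left side is non-negative, so (1) follows.

For (2), let $\Lambda=\Lambda_{\pp,1}$, with $\|x\|^2=2Q(x)$, and let $\lambda(x)$ be the number of $r\ge1$ with $x\in\Lambda_{\pp,r}$. By \eqref{eq:local},
$$
(P\cdot\mathcal Z(m))_\pp=\sum_{Q(x)=m}\lambda(x).
$$
Condition (a) of Lemma \ref{lem:separation} holds because the $\Lambda_{\pp,r}$ are groups. Condition (b) follows from (1), and (c) follows from the assumption on the rank. The lemma gives (2).
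\end{proof}

\section{The proofs of Theorems \ref{theo:limit} and \ref{maintheo}}\label{sect:Proof}

Write $I(m)=i_P(m)+i_{\rm bad}(m)$. Then $i_{\rm bad}(m)\ge0$, and Corollary \ref{cor:bounds} gives
\begin{equation}\label{eq:bad}
\sum_{m\le X}i_{\rm bad}(m)\ll X^\theta\log^3X .
\end{equation}

\subsection{Proof of Theorem \ref{theo:limit}}

Let $\phi_0$ be the $e_0$-component of $\phi_P$. We compute $\phi_0(iv)$ for $0<v\le1$ in two ways.

First, $\phi_P(-1/\tau)=\tau^k\rho_L(S)\phi_P(\tau)$. Take $\tau=i/v$, and notice that $e(\frac k4)e(\frac{2-n}8)=-1$. The behavior at infinity in Theorem \ref{theo:modularity} gives
$$
\phi_0(iv)=\frac{v^{-k}}{\sqrt D}\Big(h(P)-\frac12\log v\Big)+O(v^{\frac12-k}).
$$

Second, we use the Fourier expansion, which converges absolutely since $\phi_P$ is smooth. Recall that $\theta\le k-\frac34$. The boundary terms contribute $O(v^{\frac12-k})$ by Lemma \ref{lem:boundary}(1), and so do the numbers $i_{\rm bad}(m)$ by \eqref{eq:bad}. The Green functions are summed by Proposition \ref{prop:sum}(2). Hence
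$$
\phi_0(iv)=\sum_{m\ge1}i_P(m)e^{-2\pi mv}+\frac{\log2}{2\sqrt D}\,v^{-k}+O(v^{\frac12-k}).
$$

Comparing the two expressions and putting $y=2v$, we obtain
$$
\sum_{m\ge1}i_P(m)e^{-\pi my}=\frac{2^k}{\sqrt D}\,y^{-k}\Big(h(P)-\frac12\log y\Big)+O(y^{\frac12-k}),\qquad0<y\le2 .
$$
The left side has non-negative terms and decreases exponentially as $y\to\infty$. So its Mellin transform converges for $\Re(s)>k$ and equals $\pi^{-s}\Gamma(s)\zeta_P(s)$. Finally,
$$
\int_0^1y^{s-k}\Big(h(P)-\frac12\log y\Big)\frac{dy}y=\frac{h(P)}{s-k}+\frac1{2(s-k)^2},
$$
and the rest of the Mellin transform is holomorphic for $\Re(s)>k-\frac12$. Since $2^{k-1}=2^{n/2}$, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{maintheo}}

Now $n\ge3$, so $\theta=n/2$. As $v\to\infty$, one has
$$
E(\tau,0)=e_0+O(v^{1-k}),\qquad E'(\tau,0)=(\log v)e_0+O(v^{1-k}\log v).
$$
By Theorem \ref{theo:modularity}, the modular form
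$$
F=\phi_P+h(P)E(\tau,0)+\frac12E'(\tau,0)
$$
is therefore $O(v^{-1/2})$. Lemma \ref{lem:Hecke}, with $\alpha=\frac12$, gives $F(m,1/m)\ll m^{\frac n2-\frac14}\log^22m$. The boundary terms satisfy the same bound by Lemma \ref{lem:boundary}(2). So
$$
I(m)+h(P)a(m)+\frac1{2d}\sum_\sigma\big(\Xi_\sigma(m,1/m)+b(m,1/m)\big)\ll m^{\frac n2-\frac14}\log^22m .
$$
Inserting Proposition \ref{prop:single}, we obtain the formula of the theorem with
$$
S(m)=i_{\rm bad}(m)+\frac1{2d}\sum_\sigma\Xi_\sigma(m,1)\ge0 .
$$
The bound for $\sum_{m\le X}S(m)$ follows from \eqref{eq:bad} and Proposition \ref{prop:sum}(1).

It remains to prove the last assertion. By \cite[Theorem 11]{BKuss}, $-a(m)$ is a positive constant times $m^{n/2}$ times a product of local densities. A maximal $\Z_p$-lattice of rank at least $5$ splits a hyperbolic plane, so its densities are bounded below uniformly in $m$. They are also bounded above, and are $1+O(p^{-3/2})$ for $p\nmid2D$. Hence $-a(m)\asymp m^{n/2}$.

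Since $S(m)\ge0$, the upper limit is at most $h(P)$. An interval $[X,2X]$ contains $O(\log^4X)$ integers with $S(m)>m^{n/2}/\log2m$. So there are $O(\log^5X)$ such integers up to $X$. Away from them, the quotient is $h(P)+O(1/\log2m)$. \qed

\begin{remark}
By Corollary \ref{cor:bounds}(2), both theorems remain true if one deletes from \eqref{eq:im} finitely many good primes at which $\Lambda_{\pp,1}$ has rank at most $n$. For example, one may delete any finite set of ordinary primes in Corollary \ref{cor:Faltings}.
\end{remark}

\subsection{Proof of Corollary \ref{cor:Faltings}}

For $g=1$, let $L$ be the lattice of integral $2\times2$ matrices of trace zero, with $Q=\det$. This is the lattice of \cite{DY} for $N=1$. For $g=2$, let $L$ be the orthogonal complement of the polarization in $H^2(A(\C),\Z)$, with the negative of the cup product. In both cases $L$ is maximal, $D=2$ and $n=2g-1$.

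The stack $\mathcal M$ is then the moduli stack of principally polarized abelian varieties of dimension $g$, and the special endomorphisms are those described in the introduction; see \cite{KR} for $g=2$. The bundle $\omega$ is the square of the Hodge bundle if $g=1$, and its determinant if $g=2$. Its canonical extension comes from the semi-abelian scheme over the boundary. The hypothesis on $A$ says that its moduli point $P$ lies on no special divisor.

We compare the metrics. Let $\eta$ be a holomorphic $g$-form on $A(\C)$. If $g=1$, the section $\eta^{\otimes2}$ corresponds to the endomorphism
$$
w:\xi\mapsto\frac1{2\pi i}\Big(\int\xi\wedge\eta\Big)\eta
$$
of $H^1(A(\C),\C)$. Then $|(w,\bar w)|=|\tr(w\bar w)|=\|\eta\|^4$. If $g=2$, the section $\eta$ corresponds, because of the Tate twist, to $w=(2\pi i)^{-1}[\eta]\in L_\C$. Then $|(w,\bar w)|=\|\eta\|^2$. So \eqref{eq:metric} gives
$$
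h(P)=\frac2g\,h_{\Fal}(A)+\frac12(\log4\pi+\gamma).
$$
Since $2^{n/2}/\sqrt D=g$, the corollary follows from Theorem \ref{theo:limit}. \qed

\end{document}
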